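# Homological mirror symmetry outside codimension two for affine log Calabi–Yau varieties

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $U$ be an affine log Calabi–Yau variety of any dimension with maximal boundary, and let $Y=\operatorname{Spec}SH^0(U)$ be its intrinsic mirror. We prove that $Y$ is a normal variety. Outside finitely many characteristics, we prove that the wrapped Fukaya category of $U$, restricted to the smooth locus of $Y$, is the derived category of coherent sheaves, possibly twisted by a Brauer class. In particular, homological mirror symmetry holds in full whenever $Y$ is smooth. No toric model, cluster structure, torus fibration or Lagrangian section is assumed.

## 1. Results

Let $M$ be a smooth connected complex projective variety of dimension $n\ge1$, and let $D=D_1+\dots+D_r$ be a simple normal crossing divisor with $K_M+D\sim0$. Assume that some divisor $\sum w_iD_i$ with all $w_i>0$ is ample, and that $D$ has a zero-dimensional stratum (a *corner*). We call $U=M\setminus D$ an *affine log Calabi–Yau variety with maximal boundary*, and $(M,D)$ a *model* of $U$.

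Let $\mathcal W_k$ be the split-closed $\mathbb Z$-graded wrapped Fukaya category of $U$ over $k$, and put
$$R_k=SH^0(U;k),\qquad Y_k=\operatorname{Spec}R_k .$$
The category $\mathcal W_k$ is $R_k$-linear, so it can be restricted to an open set $V\subset Y_k$. The restriction $\mathcal W_k|_V$ is the split closure of the quotient by the objects supported on $Y_k\setminus V$.

Let $T\subset U$ be a small $n$-torus linking a corner. Its homology class is not torsion, because the holomorphic volume form has nonzero integral over it. Let $N\ge1$ generate the image of $H^n(U;\mathbb Z)\to H^n(T;\mathbb Z)=\mathbb Z$. Thus $N=1$ as soon as some locally finite cycle meets $T$ once. This always holds for $n\le2$.

**Theorem A.** *For every field $k$, the scheme $Y_k$ is geometrically integral and geometrically normal, of dimension $n$. In particular, its smooth locus $Y_k^{\rm sm}$ has complement of codimension at least two.*

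**Theorem B.** *Let $k$ be a field in which $N\neq0$, for example any field of characteristic zero. There are a Brauer class $\alpha$ on $Y_k^{\rm sm}$ with $N\alpha=0$ and an equivalence*
$$\mathcal W_k|_{Y_k^{\rm sm}}\;\simeq\;D^b\mathrm{Coh}(Y_k^{\rm sm},\alpha).$$
*It sends a Lagrangian brane $L$ to a complex of rank $L\cdot T$. Over $Y_k^{\rm sm}$, the module $SH^j(U;k)$ is the sheaf of $j$-vector fields. If $Y_k$ is smooth, then $\mathcal W_k\simeq D^b\mathrm{Coh}(Y_k,\alpha)$.*

**Theorem C.** *The scheme $Y_{\mathbb Z}$ is flat and of finite type over $\mathbb Z$, with fibres $Y_k$. The equivalence of Theorem B holds over $\mathbb Z[1/N]$, on the relative smooth locus.*

### Previous results

In dimension two, Hacking–Keating [HK] and Varolgüneş [V] prove homological mirror symmetry over every field, using toric models. Integer coefficients are left open in [V]. In higher dimensions mirror symmetry is known for special families, notably the cluster varieties treated by Gammage–Le [GL] and Hu–Shende [HS1, HS2].

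The strongest general results I know are Pomerleano's [P]. He proves the finiteness theorems recalled in §2, on which this paper rests. In characteristic zero he shows that $Y_k$ is reduced and Gorenstein. He obtains the equivalence of Theorem B *assuming* that $U$ has a homological section, meaning a brane $L$ with $HW^*(L,L)=SH^0(U)$ [P, Corollaries 1.4, 1.8]. No general existence theorem for such branes is known.

His results leave open whether $Y_k$ is normal, or even irreducible. Budur [B] conjectures normality for an algebraic ring that is expected to equal $R_{\mathbb Q}$.

**What is new** is Theorem A, and Theorems B and C in all dimensions with no further hypothesis on $U$.

**What is not proved.** I do not describe $\mathcal W_k$ at the singular points of $Y_k$, where one expects a crepant resolution, possibly noncommutative. I do not identify $R_k$ with the Gross–Siebert ring. I do not know whether $N>1$ occurs.

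### Method

Each polarization of a model degenerates $Y$ to a union of affine spaces. A singular divisor of $Y$ would degenerate to a union of walls of the dual complex. We show that this union is independent of the model, and then remove any given wall by a flip (§§3–4).

Irreducibility lets us compute the generic rank of wrapped Floer cohomology (§5). An algebraic theorem (§6) then shows that any generator of invertible rank can replace a homological section.

## 2. Results that we use

### The dual complex

Blowing up strata gives new models of $U$, so we may assume that the dual complex $\Delta$ is simplicial. We call its faces with $n$ vertices *facets*, and those with $n-1$ vertices *walls*. The connectedness theorems for Calabi–Yau pairs [K, §4.4], [KX] give the following facts.

- Every face lies in a facet.
- Every wall corresponds to a stratum $\mathbb P^1$ and lies in exactly two facets.
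- The complex $\Delta$ and its links are connected whenever they have positive dimension.

Hence any two facets are joined by a chain of facets sharing walls. In particular, $[T]$ is independent of the corner up to sign.

Let $\Sigma\subset\mathbb R^r$ be the cone over $\Delta$, with rays generated by $e_1,\dots,e_r$ and set of lattice points $\Sigma_{\mathbb Z}$. The Stanley–Reisner ring $SR=k[x_1,\dots,x_r]/I_\Delta$ has basis $\{x^v:v\in\Sigma_{\mathbb Z}\}$. It is reduced of pure dimension $n$. By Hochster's formula and the connectedness of links, it satisfies Serre's condition $S_2$.

A *polarization* is a vector $w\in\mathbb Q_{>0}^r$ with $\sum w_iD_i$ ample. We also regard $w$ as a linear function on $\Sigma$. Let $\psi_w$ be a Kähler potential on $U$ for this divisor, and let $\lambda_w=-d^c\psi_w$. We normalize so that small loops around $D_i$ have action tending to $w_i$.

### Action filtrations

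For a Liouville domain $K$ and $f\in SH^0(K)$, let $\deg_Kf$ be the infimum of the $c$ such that $f$ comes from Floer cohomology at slope $c$. We use the standard properties of Viterbo transfer for exact embeddings [CO]. It is a ring homomorphism, it is functorial and homotopy invariant, and it does not increase degree.

For a finite-type Liouville form $\lambda$ on $U$, put $\deg_\lambda=\sup_K\deg_K$, where $K$ runs over large Liouville domains in $U$. Here $U$ is not completed. Interleaving two exhaustions shows that the filtered ring $(SH^0,\deg_\lambda)$ is invariant under exact symplectomorphisms of $(U,\lambda)$.

### Floer theory

Let $k$ be a field and $R=R_k$.

**(F1)** [CDGG, GPS, G1, G2]. The category $\mathcal W_k$ is generated by cocores and is homologically smooth. The open–closed and closed–open maps are isomorphisms
$$HH_{n-*}(\mathcal W_k)\cong SH^*(U;k)\cong HH^*(\mathcal W_k).$$
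The class in $HH_n$ corresponding to $1$ is a weak Calabi–Yau structure.

**(F2)** [GP, Theorem 1.1], [P, Theorems 1.1, 1.2]. We have $SH^{<0}(U;k)=0$, and each $HW^*(L,L')$ is a finitely generated $R$-module. Each polarization gives a filtration $F^w$ of $R$ with $\operatorname{gr}_wR\cong SR$, where $\deg x_i=w_i$.

We also need two facts from the constructions behind (F2).

**(F3)** [GP, §2]. The filtration $F^w$ is obtained as follows. The Kähler form is deformed through forms $\omega_t=\omega_0+d\beta_t$ on $M$, for which all strata are symplectic, to a form that is standard near $D$. This form has a standard primitive $\theta_w$ on $U$, which differs from $\lambda_w+\beta_1$ by an exact form. Then $F^w$ is the limit of the action filtrations of exhausting domains. That is, $F^w_c=\{\deg_{\theta_w}\le c\}$.

**(F4)** [P, §4.4], using [M, §5]. Two branes $L,L'$ can be deformed so that the following hold.

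- Their chords form finitely many families. Each family arises from a short chord over a stratum $\bigcap_{i\in I}D_i$ by adding winding vectors $v\in\mathbb N^I$. The filtration level is $w(v)+O(1)$.
- Where chords occur near a corner, the Hamiltonian depends only on the $n$ action coordinates. There each brane is a finite union of sheets on which the $n$ angle coordinates are constant.
- The filtration gives a spectral sequence of $SR$-modules converging to $\operatorname{gr}HW^*(L,L')$. Its first page is finitely generated.

By (F2), the Rees construction is a flat degeneration of $Y_k$ to $\operatorname{Spec}SR$ with a contracting $\mathbb G_m$-action. Hence $Y_k$ is reduced, $S_2$ and of pure dimension $n$, since these conditions are open in flat families. It is connected, because an idempotent of positive degree would have nilpotent symbol.

## 3. Comparing polarizations

**Lemma 3.1.** *The manifolds $(U,\lambda_w)$ and $(U,\theta_w)$ are exact symplectomorphic.*

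*Proof.* By Moser's argument, it suffices to find functions $h_t$ on $U$ such that the vector field defined by $\iota_{X_t}\omega_t=dh_t-\dot\beta_t$ is complete on $U$. We start from $h_t=0$ and correct it one stratum at a time, as in Thom–Mather theory.

Let $D^{<j}$ be the union of the strata of dimension less than $j$. Let $\delta_j$ be a regularized distance to $D^{<j}$, with $\delta_0=1$. Suppose inductively that $X_t$ is Lipschitz on $M$, tangent to the strata in $D^{<j}$, and smooth off $D^{<j}$, with
$$|\nabla^mX_t|=O(\delta_j^{1-m})\qquad(m\ge1).$$

Let $Z$ be a closed stratum of dimension $j$, and let $\nu$ be the $\omega_t$-normal component of $X_t|_Z$. It vanishes on $Z\cap D^{<j}$, so $|\nabla^m\nu|=O(\delta_j^{1-m})$ for all $m\ge0$.

Take the fibrewise linear function $-\omega_t(\nu,\cdot)$ on a tubular neighbourhood of $Z$. Multiply it by a cutoff function of $\operatorname{dist}(\cdot,Z)/\epsilon\delta_j$, and add the result to $h_t$. For small $\epsilon$, the supports for different $Z$ are disjoint off $D^{<j}$.

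The added function has $m$-th derivatives $O(\delta_j^{2-m})$. Its Hamiltonian field is therefore Lipschitz, vanishes on $D^{<j}$, and cancels $\nu$ along $Z$. Since $\delta_{j+1}=O(\delta_j)$, the induction continues.

At the end, $X_t$ is Lipschitz on $M$ and tangent to every $D_i$. Its flow therefore preserves $U$. ∎

We may thus identify the degree function $\deg_w$ of $F^w$ with $\deg_{\lambda_w}$.

**Proposition 3.2.** *Let $w,w'$ be polarizations of two models, one of which dominates the other. Suppose that $w<aw'$ coefficientwise on the dominating model, for some real $a>0$. Then there is a $k$-algebra automorphism $\phi$ of $R$ such that*
$$\deg_w\phi(f)\le a\deg_{w'}f\qquad\text{for all }f\in R.$$

*Proof.* Put $\psi_t=(1-t)\psi_w+ta\psi_{w'}$ and $\lambda_t=-d^c\psi_t$. Each $\psi_t$ is strictly plurisubharmonic and has logarithmic poles with positive coefficients along the whole boundary. So the critical points of all the $\psi_t$ lie in one compact set.

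The Moser field of $\lambda_t$ is minus the Kähler gradient of $a\psi_{w'}-\psi_w$. This function is exhausting, so the forward flow exists. It gives exact embeddings $j_t:(U,\lambda_0)\to(U,\lambda_t)$.

Given a large Liouville domain $K$, choose $C$ so that $j_t(K)\subset K_t=\{\psi_t\le C\}$ for all $t$. The $(K_t,\lambda_t)$ form a Liouville homotopy, and the transfer map of $j_0$ is the identity. Hence the transfer map of $j_1$ is the continuation isomorphism $\phi$, which does not depend on $K$. Transfer does not increase degree. Now take the supremum over $K$. ∎

## 4. Proof of Theorem A

We may assume that $k$ is algebraically closed. Replacing $U$ by $U\times(\mathbb C^*)^2$ replaces $Y$ by $Y\times\mathbb G_m^2$, by the Künneth formula. So we may also assume $n\ge3$. Since $Y$ is connected and $S_2$, it suffices to show that it is smooth in codimension one.

Suppose not. Let $J\subset R$ be the radical ideal of the singular locus, which then has dimension $n-1$. Every automorphism of $R$ preserves $J$.

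The scheme $\operatorname{Spec}\operatorname{gr}_w(R/J)$ has dimension $n-1$. It lies in the singular locus of $\operatorname{Spec}SR$, because smoothness is open in flat families. That locus is the union of the coordinate subspaces $\mathbb A^\tau$ over the walls $\tau$. So its top-dimensional cycle is a nonzero effective sum $\sum_\tau m_\tau[\mathbb A^\tau]$.

We record this cycle as a measure on $\Sigma$,
$$\mu_w=\sum_\tau m_\tau\,\mathrm{Leb}_\tau ,$$
where $\mathrm{Leb}_\tau$ is lattice-normalized Lebesgue measure on the cone over $\tau$. The leading term of the Hilbert function is then
$$e(w):=\lim_{c\to\infty}\frac{(n-1)!}{c^{n-1}}\dim F^w_c(R/J)=\sum_\tau \frac{m_\tau}{\prod_{i\in\tau}w_i}=\int_\Sigma e^{-w}\,d\mu_w. \tag{1}$$

Consider the hyperplanes $\{w_i=w(v)\}$ for $v\in\Sigma_{\mathbb Z}\setminus\{e_i\}$. They are locally finite in $\mathbb R^r_{>0}$. Call $w$ *generic* if it lies on none of them. Call a model *fine* if $\Delta$ has three pairwise disjoint facets.

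**Lemma 4.1.** *On a fine model, $\mu_w$ is the same for all generic polarizations $w$.*

*Proof.* **Step 1: no transposition $(ij)$ is an automorphism of $\Delta$.** Suppose one is. If a facet contains $i$ but not $j$, then its neighbour across the wall opposite $i$ contains $j$. So the set of facets containing $i$ or $j$ is closed under adjacency, and hence contains all facets. This is impossible on a fine model.

**Step 2: frames.** A *$w$-frame* is a tuple $f_1,\dots,f_r\in R$ whose symbols in $\operatorname{gr}_wR$ are nonzero multiples of $x_1,\dots,x_r$. A frame gives a presentation $R=k[x]/I$ in which $F^w$ is induced by the weight filtration and $\operatorname{in}_wI=I_\Delta$.

We claim that $\mu_w=\mu_{w'}$ if $w$ and $w'$ have a common frame. By convexity of Gröbner cones, $\operatorname{in}_uI=I_\Delta$ for all $u$ on the segment $[w,w']$. Let $\tilde J\subset k[x]$ be the preimage of $J$. As above, the top-dimensional cycle of $\operatorname{in}_u\tilde J$ is a sum of coordinate subspaces, so it is torus invariant.

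For $u'$ near $u$, the ideal $\operatorname{in}_{u'}\tilde J$ is a flat limit of torus translates of $\operatorname{in}_u\tilde J$ [S, Proposition 1.13]. It therefore has the same top-dimensional cycle. So the cycle is constant along the segment, which proves the claim.

**Step 3: nearby polarizations.** Let $w^0\in\mathbb R^r_{>0}$ be ample. Choose $\delta>0$ so that, for each coordinate $c$ of $w^0$, the only value of $w^0$ on $\Sigma_{\mathbb Z}$ in $[c-2\delta,c+2\delta]$ is $c$.

Let $w,w'$ be polarizations close to $w^0$. Proposition 3.2, with $a$ close to $1$, gives
$$\phi(F^{w'}_{c\pm\delta})\subset F^w_{a(c\pm\delta)}=F^w_{c\pm\delta}.$$
By (F2) the two sides have the same dimension. We may transport $F^{w'}$ by $\phi$ without changing $\mu_{w'}$. After doing so, the spaces $F_{c\pm\delta}$ and $Q_c=F_{c+\delta}/F_{c-\delta}$ are the same for $w$ and $w'$.

If $c=w^0_i$ and $\dim Q_c=1$, any element with nonzero class in $Q_c$ serves as $f_i$ for both polarizations. When $w^0$ is generic, this gives a common frame. So $\mu_w$ is constant on each chamber.

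**Step 4: crossing a hyperplane.** Let $w^0$ lie on exactly one hyperplane $\{w_i=w(v)\}$, and put $c=w^0_i$. Then $Q_c$ has dimension two, and the spaces $Q_{c'}$ for the other coordinate values have dimension one. Take $w,w'$ near $w^0$ on opposite sides. Each determines a line in $Q_c$, spanned by the elements of lower degree. Call these lines $\ell$ and $\ell'$.

Suppose first that $v$ is not one of the $e_j$. Label the sides so that $w_i>w(v)$. Choose common elements $f_l$ for $l\ne i$, and complete them to a $w'$-frame. Then $f_i$ and $f^v$ form a basis of $Q_c$, and $f^v$ spans $\ell$. So this is also a $w$-frame.

Now suppose $v=e_j$. Take $w_i<w_j$, and let $w'$ be $w$ with these two coordinates exchanged. If $\ell\ne\ell'$, choose $f_i$ spanning $\ell$ and $f_j$ spanning $\ell'$. This gives a common frame.

If $\ell=\ell'$, then exchanging $f_i$ and $f_j$ turns a $w$-frame into a $w'$-frame. Both filtrations are then generated by the same elements with the same degrees. So $(ij)$ preserves $I_\Delta$, contrary to Step 1. ∎

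For a fine model, write $\mu_M$ for this measure and $\Gamma(M)\subset\Sigma$ for its support. The support is a nonempty union of walls.

**Lemma 4.2.** *If $\pi:M'\to M$ is a toroidal modification of fine models, then $\Gamma(M')=\Gamma(M)$.*

*Proof.* Identify $\Sigma'$ with a subdivision of $\Sigma$. Given a generic polarization $w$ of $M$, choose generic polarizations $w'$ of $M'$ converging to $\pi^*w$. Proposition 3.2, applied in both directions, gives $e(w')\to e(w)$. By (1),
$$\int e^{-w}\,d\mu_{M'}=\int e^{-w}\,d\mu_M .$$
By continuity this holds on an open subset of $\mathbb R^r$. The two measures have the same Laplace transform, so they are equal. ∎

**Lemma 4.3.** *Suppose that $n\ge3$ and that $\Delta$ has four pairwise disjoint facets. For every wall $\tau$ there are toroidal modifications of fine models $M\leftarrow M_3\to M_2$ such that the cone over $\tau$ is not contained in the union of the walls of $M_2$.*

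*Proof.* Let $C\cong\mathbb P^1$ be the stratum of $\tau$. It meets two further components $D_\pm$, at points $p_\pm$. Put $d_i=D_i\cdot C$ for $i\in\tau$.

**Contracting $C$.** Choose a large multiple $A$ of a polarization such that:

- $H^1(M,I_C(A))=0$;
- the sections of $I_C(A)$ generate it and separate the points of $M\setminus C$;
- the degree $m=A\cdot C$ exceeds every $d_i$.

Let $I$ be the ideal of the subscheme $mp_+\subset C$. Since $(I/I_C)(A)\cong\mathcal O_C$, the sheaf $I(A)$ is globally generated.

In boundary coordinates at $p_+$ we have $I=(x^m,y_1,\dots,y_{n-1})$. Its blow-up $\pi:M_1\to M$ is the toroidal modification given by star subdivision at
$$e'=e_++m\sum_{i\in\tau}e_i.$$
Let $E$ be the exceptional divisor and $C_1$ the strict transform of $C$. The variety $M_1$ is smooth along $C_1$, and the normal bundle of $C_1$ is $\bigoplus_{i\in\tau}\mathcal O(d_i-m)$.

The divisor $\pi^*A-mE$ is base-point free, and all its boundary coefficients are positive. It has degree zero on $C_1$. It has positive degree on curves in $E$, by relative ampleness, and on all other curves, by the separation property. So it defines a contraction $M_1\to M_0$ of exactly $C_1$. Here $M_0$ is normal and projective, and $M_0\setminus U$ is the support of an effective ample divisor.

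**The contraction is toroidal.** We argue as in [NXY]. The conormal bundle of $C_1$ is ample, so line bundles on the formal neighbourhood of $C_1$ are determined by their degree. Hence on that neighbourhood there are meromorphic functions $x,y_i$ with divisors $E-D_-$ and $D_i+(m-d_i)D_-$.

The tuples $(x,y_i)$ and $(x^{-1},x^{m-d_i}y_i)$ are coordinates on its two charts. So the formal neighbourhood, with its boundary, is toric. Its two cones $\langle e',\tau\rangle$ and $\langle e_-,\tau\rangle$ are glued by the relation
$$e'+e_-=\sum_{i\in\tau}(m-d_i)e_i .$$
Their union $\sigma$ is the cone over a bipyramid. By the theorem on formal functions, $U\subset M_0$ is a toroidal embedding. Its cone complex $\Sigma_0$ is obtained from that of $M_1$ by merging these two cones into $\sigma$.

**Resolving differently.** Since $|\tau|\ge2$, we can choose positive integers $a_i,b_i$ such that
$$a=e'+\sum_{i\in\tau} a_ie_i,\qquad b=e_-+\sum_{i\in\tau} b_ie_i$$
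have primitive sum $a+b\in\mathbb Z^\tau$. Then $a$ and $b$ are interior to $\sigma$, and $\langle a,b\rangle$ is a smooth cone.

Star subdivide $\Sigma_0$ at $a$ and then at $b$. Then resolve by star subdivisions that leave smooth cones intact. This gives a smooth projective subdivision $\Sigma_2$ containing the cone $\langle a,b\rangle$. Let $\Sigma_3$ be a smooth projective common refinement of $\Sigma_2$ and the complex of $M_1$.

Let $M_2$ and $M_3$ be the corresponding modifications [KKMS]. They are models, because toroidal modifications are log crepant and these ones have relatively ample divisors supported on the boundary. They are fine, because three of the four disjoint facets remain cones of $\Sigma_0$.

The point $a+b$ lies in the relative interior of the cone over $\tau$. Every wall of $\Sigma_2$ through it contains $a$, and so meets that cone in dimension at most $n-2$. Hence the walls of $\Sigma_2$ do not cover the cone over $\tau$. ∎

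To finish, blow up strata until $\Delta$ has four pairwise disjoint facets, and choose a wall $\tau$ in $\Gamma(M)$. Take $M_2,M_3$ as in Lemma 4.3. By Lemma 4.2, $\Gamma(M)=\Gamma(M_3)=\Gamma(M_2)$, which is a union of walls of $M_2$. This contradicts Lemma 4.3 and proves Theorem A. ∎

## 5. The generic rank of wrapped Floer cohomology

We now know that $R$ is a domain, so finitely generated $R$-modules have a rank. Graded branes are oriented, so $L\cdot T$ is defined.

**Proposition 5.1.** *For all branes $L,L'$ and every field $k$,*
$$\sum_j(-1)^j\operatorname{rank}_RHW^j(L,L')=(L\cdot T)(L'\cdot T).$$

*Proof.* For a finitely generated weight-graded $SR$-module $Q$, put
$$\rho(Q)=\lim_{c\to\infty}\frac{\dim Q_{\le c}}{\dim SR_{\le c}} .$$
This is additive in exact sequences and unchanged by shifts of weight. Hence the alternating sum $\sum_j(-1)^j\rho(E^j_s)$ is the same for all pages $E_s$ of the spectral sequence in (F4).

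The boundaries form an ascending chain of submodules of the Noetherian module $E_1$, so the sequence degenerates at a finite page. The module $\operatorname{gr}HW^j$ is finitely generated, so the filtration on $HW^j$ is a good filtration. Since $R$ is a domain, $\rho(\operatorname{gr}HW^j)=\operatorname{rank}_RHW^j$.

It remains to count, with signs, the chords of level at most $c$. Chords over strata of positive dimension contribute $O(c^{n-1})$.

At a corner $p$, let $T_p$ be a level set of the action coordinates. Let $\varepsilon_a$ and $\varepsilon'_b$ be the signs with which the sheets of $L$ and $L'$ meet $T_p$. The local model is that of cotangent fibres in $T^*T^n$. Each pair of sheets and each winding vector contributes one chord. Its degree is even exactly when the two fibres are oriented alike, so its sign is $\varepsilon_a\varepsilon'_b$.

Each winding vector therefore contributes
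$$\sum_{a,b}\varepsilon_a\varepsilon'_b=(L\cdot T_p)(L'\cdot T_p)=(L\cdot T)(L'\cdot T).$$
Over all corners, the number of winding vectors of level at most $c$ is $\dim SR_{\le c}+O(c^{n-1})$. ∎

## 6. Calabi–Yau algebras with smooth centre

All functors in this section are derived. For a dg algebra $\Lambda$ over a commutative $k$-algebra $S$, write
$$\Lambda^e=\Lambda\otimes_k\Lambda^{\rm op},\qquad \Lambda^e_S=\Lambda\otimes_S\Lambda^{\rm op}=\Lambda^e\otimes_{S^e}S,\qquad X^!=\operatorname{Hom}_{\Lambda^e}(X,\Lambda^e).$$
If $\Lambda$ is smooth over $k$, then $HH_n(\Lambda)$ is the group of bimodule maps $\Lambda^![n]\to\Lambda$. A weak Calabi–Yau structure is a class for which this map is an isomorphism.

Following Toën [T], $\Lambda$ is *derived Azumaya* if it is a perfect $S$-module with full support and $\Lambda^e_S\to\operatorname{End}_S\Lambda$ is an isomorphism.

**Theorem 6.1.** *Let $S$ be a smooth $k$-domain of dimension $n$, and let $\Lambda$ be a dg $S$-algebra. Assume:*

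1. *$\Lambda$ is smooth over $k$ and has a weak Calabi–Yau structure $\eta\in HH_n(\Lambda/k)$.*
2. *The map $S\to HH^0(\Lambda/k)$ is an isomorphism.*
3. *$\Lambda$ is perfect over $S$, and its Euler characteristic $\chi$ is nonzero in $k$.*

*Then $\Lambda$ is derived Azumaya over $S$, and $HH^j(\Lambda/k)\cong\wedge^j\mathcal T_S$.*

Step 2 of the proof is modelled on Abouzaid's generation criterion [A].

*Proof.* We may localize. So assume that $HH_n(S)=\Omega^n_S$ is free on a form $\Omega$, and that $\Lambda$ is quasi-isomorphic to a finite complex of free $S$-modules. Let $\iota:S\to\Lambda$ be the structure map.

**Step 1: $\iota_*\Omega$ is a weak Calabi–Yau structure.** By hypotheses 1 and 2, $HH_n(\Lambda)=S\eta$. So $\iota_*\Omega=u\eta$ for some $u\in S$.

By hypothesis 3, restriction of scalars is an $S$-linear functor $\operatorname{Perf}\Lambda\to\operatorname{Perf}S$. It induces an $S$-linear map $\operatorname{tr}:HH_n(\Lambda)\to\Omega^n_S$. The composite $\operatorname{tr}\circ\,\iota_*$ is induced by $-\otimes_S\Lambda$. By additivity of Hochschild homology, it is multiplication by $\chi$. Thus
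$$\chi\,\Omega=u\operatorname{tr}(\eta).$$
The left side generates $\Omega^n_S$, so $u$ is a unit.

**Step 2: the multiplication $m:\Lambda^e_S\to\Lambda$ splits over $\Lambda^e_S$.** For a perfect bimodule $X$ we have $\operatorname{Hom}_{\Lambda^e}(X^!,X')=X\otimes_{\Lambda^e}X'$, naturally in both variables. Hence the bimodule map corresponding to $\iota_*\Omega$ is the composite
$$\Lambda^![n]\xrightarrow{\,m^!\,}(\Lambda^e\otimes_{S^e}S)^![n]=\Lambda^e\otimes_{S^e}S^![n]\xrightarrow{\,1\otimes\Omega\,}\Lambda^e\otimes_{S^e}S\xrightarrow{\,m\,}\Lambda, \tag{2}$$
where $S^!=\operatorname{Hom}_{S^e}(S,S^e)$.

Each arrow in (2) is a map of $\Lambda^e_S$-modules. To see this, note that $\Lambda^e_S$-modules are the $S$-module objects in the $S^e$-linear category of $\Lambda^e$-modules. The functor $(-)^!$ is $S^e$-linear, up to the exchange of factors, which fixes $S$. So it carries the $S$-module map $m$ to an $S$-module map.

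For the middle arrow, $S^![n]$ and $S$ have cohomology only in degree zero. So $\Omega:S^![n]\to S$ is a map of ordinary $S$-modules, and the middle arrow is its base change.

By Step 1, the composite (2) is an isomorphism. So $m$ has a section over $\Lambda^e_S$.

**Step 3: fibres.** The relative centre $\mathcal Z=\operatorname{Hom}_{\Lambda^e_S}(\Lambda,\Lambda)$ is now a summand of $\Lambda$. So it is perfect over $S$, and its formation commutes with base change.

Let $\kappa$ be an algebraically closed field over $S$, and put $H=H^*(\Lambda\otimes_S\kappa)$. The multiplication $H\otimes_\kappa H\to H$ splits as a bimodule map. So $H$ is a finite-dimensional separable algebra. It is therefore a product of endomorphism algebras of graded vector spaces.

Since $H$ is a projective bimodule, $H^*(\mathcal Z\otimes_S\kappa)$ is the graded centre of $H$. This lies in degree zero, and its dimension is the number of factors of $H$. Hence $\mathcal Z$ is a vector bundle placed in degree zero.

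**Step 4: there is one factor.** By the Hochschild–Kostant–Rosenberg theorem, the $\Lambda^e_S$-module
$$\Lambda^e_S\otimes_{\Lambda^e}\Lambda=(S\otimes_{S^e}S)\otimes_S\Lambda$$
has a canonical filtration with quotients $\Omega^j_S\otimes_S\Lambda[j]$. Applying $\operatorname{Hom}_{\Lambda^e_S}(-,\Lambda)$ gives
$$HH^j(\Lambda/k)\cong\mathcal Z\otimes_S\wedge^j\mathcal T_S.$$
Hypothesis 2 now gives $\mathcal Z=S$. So every $H$ is a single graded matrix algebra. The map $\Lambda^e_S\to\operatorname{End}_S\Lambda$ of perfect complexes is then an isomorphism on every fibre, and hence an isomorphism. ∎

The condition on $\chi$ cannot be dropped. In characteristic $p$, the enveloping algebra of the Heisenberg Lie algebra satisfies the other hypotheses with $S=k[x^p,y^p,z]$. It has $\chi=p^2$, and it is not Azumaya along $z=0$.

## 7. Proofs of Theorems B and C

**Proof of Theorem B.** The classes of the cocores generate $H^n(U;\mathbb Z)$. So there is a direct sum $G$ of shifted cocores with $G\cdot T=N$. By adding summands $L\oplus L[1]$ we may assume that every cocore occurs. Then $\mathcal W_k=\operatorname{Perf}\Lambda$ for $\Lambda=\operatorname{End}G$.

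Since $HH^{<0}(\Lambda)=0$, the ring $R$ is the connective cover of the $E_2$-algebra of Hochschild cochains. This makes $\Lambda$ a dg $R$-algebra, as in [P, §5]. Its cohomology is finitely generated over $R$ by (F2). Its generic Euler characteristic is $N^2$ by Proposition 5.1.

Let $S=R[1/f]$ be smooth and nonzero, and put $\Lambda_S=\Lambda\otimes_RS$. The diagonal bimodule of $\Lambda_S$ is induced from that of $\Lambda$. So $\Lambda_S$ is smooth and weakly Calabi–Yau, and $HH^*(\Lambda_S)=SH^*(U;k)[1/f]$. It is perfect over $S$ because $S$ is regular.

Theorem 6.1 now shows that $\Lambda$ is derived Azumaya over $V=Y_k^{\rm sm}$. It also identifies $SH^j$ over $V$ with $\wedge^j\mathcal T_V$.

By [T], derived Azumaya algebras on $V$ are classified up to Morita equivalence by
$$H^1_{\text{ét}}(V,\mathbb Z)\times H^2_{\text{ét}}(V,\mathbb G_m).$$
The first group vanishes because $V$ is normal. Hence $\Lambda|_V=\mathcal End(P)$ for an $\alpha$-twisted perfect complex $P$, and $\mathcal W_k|_V\simeq D^b\mathrm{Coh}(V,\alpha)$.

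We have $(\operatorname{rank}P)^2=N^2$, so after a shift $\operatorname{rank}P=N$. Then $\det P$ is an $N\alpha$-twisted line bundle, which forces $N\alpha=0$. Proposition 5.1, applied to $G$ and $L$, shows that the image of $L$ has rank $L\cdot T$. ∎

**Proof of Theorem C.** We use repeatedly that a complex of abelian groups is acyclic if it becomes acyclic after derived tensor product with every prime field.

The filtered symplectic cochain complex of [GP] is defined over $\mathbb Z$, and each filtered piece $F_c$ is a perfect complex. For every field $k$, the complex $F_c\otimes k$ has no negative cohomology. Its $H^0$ is $F^w_cR_k$, whose dimension is independent of $k$ by (F2).

By universal coefficients, $H^0(F_c)$ is free and commutes with base change. So $R_{\mathbb Z}$ is flat and $R_{\mathbb Z}\otimes k=R_k$. The map $\operatorname{gr}R_{\mathbb Z}\to SR_{\mathbb Z}$ is an isomorphism over every field, and hence an isomorphism. So $R_{\mathbb Z}$ is finitely generated.

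Generation by cocores and homological smoothness hold over $\mathbb Z$ [GPS]. The maps in (F1) are defined over $\mathbb Z$. They are isomorphisms because they are so over every field. For the same reason, the class $\eta$ is a weak Calabi–Yau structure over $\mathbb Z$. As before, $\Lambda=\operatorname{End}G$ is a dg $R_{\mathbb Z}$-algebra.

Let $\operatorname{Spec}S\subset Y_{\mathbb Z}$ be a principal open set that is smooth over $\mathbb Z[1/N]$ and has a volume form $\Omega$. Replace $\Lambda$ by $\Lambda_S$. Define $u\in S$ by $\iota_*\Omega=u\eta$. Step 1 of Theorem 6.1 shows that $u$ is a unit on every fibre, so it is a unit. Step 2 then applies unchanged and shows that $\Lambda$ is a compact $\Lambda^e_S$-module.

Consequently the functor $\Lambda\otimes_S-:D(S)\to D(\Lambda^e_S)$ and its right adjoint commute with base change. Over each prime field they are inverse equivalences, because there $\Lambda$ is Azumaya. So the unit and counit are isomorphisms over $S$.

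It follows that $\Lambda=\operatorname{Hom}_{\Lambda^e_S}(\Lambda^e_S,\Lambda)$ is perfect over $S$. It is Azumaya on every fibre, and hence Azumaya. We conclude by [T] as before. ∎

## 8. Smooth points as torus fibres

The Strominger–Yau–Zaslow picture predicts that points of the mirror are Lagrangian tori. Theorem B gives the categorical form of this prediction for every $U$, whether or not a torus fibration is known.

**Corollary 8.1.** *Let $k$ be algebraically closed, with $N\ne0$ in $k$.*

1. *Each closed point $y\in Y_k^{\rm sm}$ determines an object $P_y\in\mathcal W_k$ with $\operatorname{Ext}^*(P_y,P_y)\cong H^*(T^n;k)$. These objects are pairwise orthogonal.*
2. *Every object with $\operatorname{Ext}^{<0}=0$ and $\operatorname{Ext}^0=k$ is either a shift of some $P_y$ or supported at a singular point of $Y_k$.*
3. *If $Y_k$ is smooth, every closed connected exact graded spin Lagrangian in $U$ has the $k$-cohomology ring of $T^n$.*

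*Proof.* The twisted skyscraper sheaf at $y$ corresponds to a $\Lambda$-module with finite-dimensional cohomology. This module is perfect because $\Lambda$ is smooth, so it defines an object $P_y$. Morphisms between objects supported at smooth points can be computed on $Y_k^{\rm sm}$. This gives (1).

An object as in (2) is supported at the point defined by $R\to\operatorname{Ext}^0=k$. If that point is smooth, the object corresponds to a complex with finite-length cohomology. Any two nonzero finite-length modules over a local ring admit a nonzero map. So the vanishing of negative Ext groups forces the cohomology into a single degree. The condition $\operatorname{Ext}^0=k$ then forces length one. This gives (2).

Statement (3) follows from (2), since $HF^*(L,L)=H^*(L;k)$. ∎

## References

[A] M. Abouzaid, *A geometric criterion for generating the Fukaya category*, Publ. Math. IHÉS 112 (2010).

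[B] N. Budur, *Loops and mirrors*, arXiv:2611.14110.

[CDGG] B. Chantraine, G. Dimitroglou Rizell, P. Ghiggini, R. Golovko, *Geometric generation of the wrapped Fukaya category of Weinstein manifolds and sectors*, arXiv:1712.09126.

[CO] K. Cieliebak, A. Oancea, *Symplectic homology and the Eilenberg–Steenrod axioms*, Algebr. Geom. Topol. 18 (2018).

[G1] S. Ganatra, *Symplectic cohomology and duality for the wrapped Fukaya category*, arXiv:1304.7312.

[G2] S. Ganatra, *Cyclic homology, $S^1$-equivariant Floer cohomology, and Calabi–Yau structures*, Geom. Topol. 27 (2023).

[GL] B. Gammage, I. Le, *Mirror symmetry for truncated cluster varieties*, arXiv:2103.12232.

[GP] S. Ganatra, D. Pomerleano, *Symplectic cohomology rings of affine varieties in the topological limit*, arXiv:1811.03609.

[GPS] S. Ganatra, J. Pardon, V. Shende, *Sectorial descent for wrapped Fukaya categories*, arXiv:1809.03427.

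[HK] P. Hacking, A. Keating, *Homological mirror symmetry for log Calabi–Yau surfaces* (with an appendix by W. Lutz), arXiv:2005.05010.

[HS1] M. Hu, V. Shende, *On sinks and mirrors*, arXiv:2611.11660.

[HS2] M. Hu, V. Shende, *Ice and mirrors*, arXiv:2611.21484.

[K] J. Kollár, *Singularities of the Minimal Model Program*, Cambridge University Press, 2013.

[KKMS] G. Kempf, F. Knudsen, D. Mumford, B. Saint-Donat, *Toroidal Embeddings I*, Lecture Notes in Math. 339, 1973.

[KX] J. Kollár, C. Xu, *The dual complex of Calabi–Yau pairs*, Invent. Math. 205 (2016).

[M] M. McLean, *Affine varieties, singularities and the growth rate of wrapped Floer cohomology*, arXiv:1509.01738.

[NXY] J. Nicaise, C. Xu, T. Y. Yu, *The non-archimedean SYZ fibration*, Compos. Math. 155 (2019).

[P] D. Pomerleano, *Intrinsic mirror symmetry and categorical crepant resolutions*, arXiv:2103.01200.

[S] B. Sturmfels, *Gröbner Bases and Convex Polytopes*, AMS, 1996.

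[T] B. Toën, *Derived Azumaya algebras and generators for twisted derived categories*, Invent. Math. 189 (2012).

[V] U. Varolgüneş, *Homological mirror symmetry for affine log Calabi–Yau surfaces*, arXiv:2608.13779.
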